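\documentclass[11pt]{article}
\usepackage{amssymb,amsthm}
\usepackage[leqno]{amsmath}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Ga}{\mathbb G_a}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Imag}{Im}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\begin{document}
\title{The relative Manin--Mumford problem\\ for vector extensions of rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider an abelian scheme over a curve over $\Qb$, without non-isotrivial elliptic factors. We solve the relative Manin--Mumford problem for all subvarieties of its extensions by vector groups of rank at most two. This covers the universal extension of a family of simple abelian surfaces. The main step is a height bound for torsion points on a multisection of a vector extension, logarithmic in their order.
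\end{abstract}

\section{Introduction}

Let $A$ be an abelian scheme of relative dimension $g$ over a curve $C$ over $\Qb$, and let $G$ be an extension of $A$ by a vector group of rank $r$. The torsion points of the fibres fill countably many curves in $G$, which has dimension $g+r+1$. Suppose that they are Zariski dense in a subvariety $X$ that generates $G$ (Definition~\ref{def.gen}). The relative Manin--Mumford problem is to show that
\begin{equation}\label{eq.rmm}
\dim X\ge g+r .
\end{equation}
For a single commutative algebraic group the corresponding statement is a theorem of Hindry \cite{Hi}. For $r=0$ it was proved by Masser and Zannier when $X$ is a curve \cite{MZ}, and by Gao and Habegger in general, over any base \cite{GH}. For $r>0$, Schmidt \cite{Sc} treated curves in extensions of an elliptic scheme by $\Ga$, a case that arises in the study of Pell's equation and of elementary integration (cf.~\cite{MZ}). The analogue for extensions by tori has counterexamples (cf.~\cite{BMPZ}).

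Here we prove (\ref{eq.rmm}) for $r\le 2$ and all $X$, provided that $A$ has no non-isotrivial elliptic factor. Under the same assumption and for any $r$, we obtain
\[
\dim X\ge g+\min(r,2)
\]
(Theorem~\ref{thm.main}). Density of torsion forces $r\le g$, so the problem is solved for every vector extension of a one-parameter family of simple abelian surfaces. We do not obtain (\ref{eq.rmm}) for all $X$ when $r\ge3$, nor in the presence of non-isotrivial elliptic factors; see Remark~\ref{rem.limits}.

The known proofs in families begin by bounding the height of the parameter $t\in C$ by means of the N\'eron--Tate height. This gives nothing once $X$ dominates $A$, since $A$ has torsion points above every $t$. We use the poles of $X$ instead. A multisection of a non-split extension must go to infinity along some divisor $D$, whereas a point $x$ of order $N$ is integral away from $N$ and from the bad fibres. This leads to inequalities
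\[
h(t)\le j\,h_D(x)+O(1)\le j\log N+O(1),
\]
which are enough for the counting method of Pila and Zannier \cite{PZ}.

The final section contains finiteness statements for rank one connections on curves of genus two, for tangencies between a foliation and the torsion curves of $A$, and for critical points of the norm of the theta function.

\section{Universal extensions and Betti coordinates}

Varieties are irreducible and, unless called complex, defined over $\Qb\subset\CC$. Density refers to the Zariski topology. Let $C$ be a smooth curve, $\bar C$ its completion and $k$ an algebraic closure of its function field. A \emph{vector extension} of an abelian scheme $A$ over $C$ is an exact sequence of commutative $C$-group schemes
\[
0\longrightarrow V\longrightarrow G\stackrel{\rho}{\longrightarrow}A\longrightarrow0
\]
with $V$ a vector group. We write $g$ and $r$ for the relative dimensions of $A$ and $V$. A \emph{torsion point} is a $\Qb$-point $x$ of finite order $N(x)$ in its fibre, and $t(x)$ is its image in $C$. The map $\rho$ is bijective on torsion points and preserves orders.

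The universal extension $A^\natural$ is an extension of $A$ by the vector group $\omega_{A'}$ of invariant differentials of the dual $A'$. Every $G$ is a push-out of it, and $A^\natural$ parametrizes line bundles with integrable connection on the fibres of $A'$ (cf.~\cite{MM}, I). For $t\in C(\CC)$ the exponential map gives
\begin{equation}\label{eq.unif}
A_t^\natural(\CC)=H_1(A_t,\CC)/H_1(A_t,\ZZ).
\end{equation}
Hence torsion is dense in $A_t^\natural$, and no proper algebraic subgroup of $A^\natural_t$ maps onto $A_t$. For an abelian subscheme $B$ we have $A^\natural/B^\natural=(A/B)^\natural$.

\begin{definition}\label{def.gen}
A closed subvariety $X\subset G$ is \emph{generating} if it dominates $C$ and no component of $X_k$ lies in a proper algebraic subgroup of $G_k$.
\end{definition}

Inequality (\ref{eq.rmm}) is unaffected if we replace $C$ by an open subset of a finite cover and $X$ by a suitable component of its pull-back. So we assume that $C$ is affine, that $V=\Ga^r$, and that every abelian subvariety of $A_k$ comes from an abelian subscheme of $A$. The same then holds for the abelian subvarieties of $A_t$ when $t\in C(\CC)$ is transcendental.

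\begin{lemma}\label{lem.lift}
Let $X\subset G$ be generating, with dense torsion. After shrinking $C$, the map $A^\natural\to G$ is surjective, and $X$ is dominated by a generating subvariety $X^\natural\subset A^\natural$ with dense torsion and $\dim X^\natural\le\dim X+g-r$.
\end{lemma}
\begin{proof}
Shrink $C$ so that $\omega_{A'}\to V$ has constant rank. The image of $A^\natural$ is then a closed subgroup scheme that contains all torsion points. It contains $X$, so it equals $G$. Take for $X^\natural$ a component, dominating $X$, of the closure of the torsion points of $A^\natural$ above $X$. It is generating because a proper subgroup of $A_k^\natural$ has proper image in $A_k$.
\end{proof}

Over a simply connected open set $\Delta\subset C(\CC)$ choose a flat basis $\lambda_1,\dots,\lambda_{2g}$ of $H_1(A_t,\ZZ)$. By (\ref{eq.unif}), a point of $A^\natural$ is $\exp(\sum\beta_i\lambda_i)$, where
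$\beta=(\beta_i)\in\CC^{2g}$ is holomorphic and defined modulo $\ZZ^{2g}$. We use the basis to identify $H_1(A_t,\CC)$ with $\CC^{2g}$. The level sets of $\beta$ are the \emph{horizontal curves}. Those with $\beta$ rational are pieces of the finite \'etale $C$-schemes $A^\natural[N]$. Those with $\beta$ real project to a foliation of $A$, whose leaves are the \emph{Betti leaves}.

\subsection{A description of $\beta$ via a $1$-motive}

Flat bundles carry the algebraic structure for which the connection is regular.

\begin{proposition}\label{pro.eps}
Let $S$ be a smooth complex variety and $\sigma\colon S\to A^\natural$ a morphism. There is an admissible graded-polarizable variation of integral mixed Hodge structures
\[
0\longrightarrow H\longrightarrow E\longrightarrow\ZZ(0)\longrightarrow0,\qquad H=H_1(A_S/S),
\]
and an algebraic section $\varepsilon$ of $F^0E$ such that locally
\begin{equation}\label{eq.eps}
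\varepsilon=\gamma-\textstyle\sum_i(\beta_i\circ\sigma)\lambda_i ,
\end{equation}
where $\gamma$ is a flat integral section lifting $1$.
\end{proposition}
\begin{proof}
Put $P=\rho\circ\sigma$ and let $E$ be the Hodge realization of the $1$-motive $[\ZZ\to A_S]$, $1\mapsto P$ (cf.~\cite{De}, \S10; for admissibility see \cite{An}). The dual flat bundle is the first de Rham cohomology of $A_S/S$ relative to the two sections $0,P$, with its Gauss--Manin connection. Since $\rho$ is a bundle of affine spaces, this is also the cohomology of $A_S^\natural$ relative to $0,\sigma$.

The invariant $1$-forms on $A^\natural_S$ are closed and define relative classes. These classes form a subbundle that maps isomorphically onto $H^1_{\rm dR}(A_S/S)$. Let $\varepsilon$ be the unique lift of $1$ that annihilates it. As $\varepsilon$ annihilates the holomorphic forms of $A_S$, it lies in $F^0$. If $\gamma$ is the class of the path from $0$ to $\sigma$ given by a logarithm of $\sigma$, then
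$\langle\gamma-\varepsilon,\eta\rangle=\int_\gamma\eta=\eta(\log\sigma)$
for every invariant $\eta$. This is (\ref{eq.eps}).
\end{proof}

In particular $d\beta=-\nabla\varepsilon$ is an algebraic map from $TS$ to $\Lie A_S^\natural$. We say that $\beta$ is \emph{immersive}, or \emph{submersive}, on a subvariety of $A^\natural$ if it is so on a dense open subset.

\begin{lemma}\label{lem.hor}
Let $X\subset A^\natural$ be generating, with dense torsion. If $\beta$ is not immersive on $X$, then $X=A^\natural$.
\end{lemma}
\begin{proof}
The horizontal direction is tangent to $X$ at every smooth point. So $X$ contains the component of $A^\natural[N]$ through each of its smooth torsion points. These curves are dense in $X$, hence torsion is dense in $X_k$. By Hindry's theorem \cite{Hi}, a subvariety with dense torsion of a commutative algebraic group in characteristic zero is a torsion translate of a subgroup. Since $X$ is generating, $X_k=A_k^\natural$.
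\end{proof}

By \emph{definable} we mean definable in the o-minimal structure $\RR_{\rm an,exp}$.

\begin{lemma}\label{lem.def}
Let $S\subset A^\natural$ be smooth and locally closed. Then $S(\CC)$ has a finite cover by semi-algebraic open sets $\Omega$, each carrying a definable branch of $\beta$ which is bounded on $\Omega_\RR=\Omega\cap\beta^{-1}(\RR^{2g})$.
\end{lemma}
\begin{proof}
Cover $C(\CC)$ by finitely many simply connected semi-algebraic open sets $\Delta$. Take the $\Omega$ simply connected, each above some $\Delta$. The local monodromy of $E$ is quasi-unipotent, so its flat sections on $\Omega$ are definable in an algebraic frame \cite{BM}. By (\ref{eq.eps}), $\beta$ is definable.

The uniformization of the universal abelian variety is definable on a fundamental domain \cite{PS}. On each of finitely many definable pieces of $\Delta$, the reduced homology basis differs from $(\lambda_i)$ by a constant matrix. So the real Betti coordinates $b\colon A|_\Delta\to[0,1)^{2g}$ are definable. On $\Omega_\RR$ the definable function $\beta-b\circ\rho$ has values in $\ZZ^{2g}$, and therefore has finitely many values.
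\end{proof}

\subsection{Algebraic arcs}

Let $E$ be an admissible graded-polarizable variation of integral mixed Hodge structures on a smooth complex variety $S$. Let $E_0$ be a fibre and $\mathbf M\subset{\rm GL}(E_{0,\QQ})$ the Zariski closure of the monodromy. We need the following facts.
\begin{itemize}
\item[a)] The isomorphisms $E_{s,\CC}\to E_{0,\CC}$ given by parallel transport form a leaf whose Zariski closure $\mathcal P$ is an $\mathbf M$-torsor over $S$. If an irreducible analytic curve in this leaf has dense image in $S$, its Zariski closure has dimension at least $1+\dim\mathbf M$. This is the Ax--Schanuel theorem of Bakker and Tsimerman \cite{BT}.
\item[b)] The identity component of $\mathbf M$ is normal in the generic Mumford--Tate group \cite{An}. If $E$ is pure, $\mathbf M$ is reductive (\cite{De}, 4.2.6).
\item[c)] The monodromy invariants form a constant subvariation of $E$ (\cite{SZ}; cf.~\cite{An}).
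\end{itemize}
The next statement is of Ax--Lindemann type; compare \cite{Ga}.

\begin{proposition}\label{pro.arc}
Let $S\subset A^\natural$ be smooth and locally closed, with $\beta$ an immersion on $S$. Let $\alpha\colon(\CC,0)\to(S,x)$ be a non-constant holomorphic germ such that $\beta\circ\alpha$ has values in an algebraic curve and is real on the real axis. Then there is a rational Hodge substructure $W\ne0$ of $H_1(A_{t(x)},\QQ)$ such that $\beta\circ\alpha$ has values in $\beta(x)+W_\CC$, and the germ of $\beta(x)+W_\CC$ at $\beta(x)$ lies in the image of the germ $(S,x)$.
\end{proposition}
\begin{proof}
Let $Z$ be the Zariski closure of the image of $\alpha$ in $S_\CC$. Consider $E$ and $\varepsilon$ on a smooth dense open subset $Z^\circ$, with base point $\alpha(u_0)$ for a small real $u_0$. The map
\[
f\colon\mathcal P\to E_{0,\CC},\qquad (s,\Phi)\mapsto\Phi(\varepsilon(s)),
\]
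is $\mathbf M$-equivariant. Let $Y$ be the closure of its image. The locus where $f$ has rank $\dim Y$ is $\mathbf M$-stable. After shrinking $Z^\circ$ and moving $u_0$, it is all of $\mathcal P$. By (\ref{eq.eps}), $f$ maps the lift of $\alpha$ to the leaf into an algebraic curve. Thus a) gives
\[
1+\dim\mathbf M\le1+\dim\mathcal P-\dim Y,\qquad\text{that is,}\qquad\dim Y\le\dim Z .
\]

The kernel of $\mathbf M\to{\rm GL}(H_0)$ consists of the translations by a rational subspace $W$ of $H_0$. By b), $W$ is a subvariation of $H$ and $\mathbf M/W$ is reductive. So $E_\QQ/W$ has an invariant vector lifting $1$. Now an extension of $\QQ(0)$ by a Hodge structure of type $\{(-1,0),(0,-1)\}$ contains exactly one real lift of $1$ in $F^0$. Applying this to the constant variation in c), we see that the real lift $e$ of $1$ in $F^0(E/W)$ is a flat section, hence an algebraic one.

For real $u$ the vector $\varepsilon(\alpha(u))$ is real and lies in $F^0$, so it equals $e$ modulo $W_\CC$. These points are dense in $Z$, hence $\varepsilon\equiv e$ on $Z^\circ$. Therefore $Y$ lies in a coset of $W_\CC$. Being $\mathbf M$-stable, it is that coset, and $\dim W\le\dim Z$.

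Let $\mathcal Z$ be an analytic branch of $Z$ at $x$ that contains the image of $\alpha$. Then $\beta$ embeds $\mathcal Z$ in $\beta(x)+W_\CC$, and by dimension the image is a neighbourhood of $\beta(x)$. Finally $W\neq0$ since $\alpha$ is not constant, and $W$ is a Hodge substructure at $x$ by continuity.
\end{proof}

\section{Poles of multisections}

The aim of this section is the height bound of Proposition~\ref{pro.height}. It takes the place of the N\'eron--Tate height inequality when $X$ dominates $A$. We assume $g\ge1$.

\subsection{Some definitions}

Fix a locally closed embedding $A\subset\PP^m$ with $\mathcal O(1)$ symmetric on $A_k$. Then $A$ is closed in $\PP^m\times C$, and the open sets $U_i=\{T_i\ne0\}$ given by the homogeneous coordinates are affine. Choose sections $s_i\colon U_i\to G$ of $\rho$ and put
\[
z_i(x)=x-s_i(\rho(x))\in\Ga^r,\qquad x\in\rho^{-1}(U_i).
\]

\begin{definition}
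A closed subvariety $X\subset G$ is a \emph{multisection} if $\rho\colon X\to A$ is dominant and generically finite. A prime divisor $Z\subset A$ that dominates $C$ is a \emph{pole} of $X$ if a coordinate of $z_i|_X$ has negative order at some valuation of the function field of $X$ above ${\rm ord}_Z$. Here $i$ is any index such that $Z$ meets $U_i$.
\end{definition}

The choice of $i$ does not matter, as $z_i-z_j$ comes from $U_i\cap U_j$. There are finitely many poles.

A polarization defines the \emph{Betti form} $\omega$ on $A(\CC)$ (cf.~\cite{DGH}, \S2). It is a semi-positive $(1,1)$-form, its kernel is the tangent line to the Betti leaves, and $[n]^*\omega=n^2\omega$. A prime divisor $Z$ dominating $C$ is \emph{degenerate} if $\omega^g$ vanishes on it. Equivalently, the Betti leaves are tangent to $Z$ at all its smooth points.

\begin{lemma}\label{lem.deg}
Let $Z$ be degenerate. Then $Z$ is stable under an abelian subscheme $B$ such that $A/B$ is isotrivial or elliptic. If torsion is dense in $Z$, then $Z$ is not generating.
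\end{lemma}
\begin{proof}
The second assertion follows as in Lemma~\ref{lem.hor}. For the first, fix a transcendental $t$ and a general point of a component of $Z_t$. The connected stabilizer of this component is $B_t$ for an abelian subscheme $B$, and $Z$ is stable under $B$.

Uniformize $A$ near $t$ with a period matrix $(\delta,\tau(t))$, where $\delta$ is real and constant. Let $f(t,w)=0$, $w\in\CC^g$, be a local equation of $Z$. The Betti leaves are $w=\delta a+\tau(t)b$ with $a,b$ real. Hence on $Z$
\[
f_t+f_w\,\tau'\,(\Imag\tau)^{-1}\Imag w=0 .
\]
Apply $\bar\partial$ along $Z_t$. The row vector $\eta=f_w\tau'(\Imag\tau)^{-1}$ annihilates $\bar v$ for all $v\in\ker f_w$, so it is proportional to $\overline{f_w}$.

If $\eta$ is not identically zero on $Z_t$, the class of $f_w$ in $\PP^{g-1}$ is both holomorphic and antiholomorphic on an open set. It is then constant, and $B$ has codimension one. Otherwise $f_w\tau'=0$. The vectors $f_w$ span the space of holomorphic $1$-forms on $A_t/B_t$, because a constant vector field annihilated by all of them preserves the component. So the Kodaira--Spencer map of $A/B$ vanishes at the transcendental point $t$, and $A/B$ is isotrivial.
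\end{proof}

\begin{lemma}\label{lem.nopole}
Suppose that $A_k$ has no non-isotrivial elliptic factor and that all poles of the multisection $X$ are degenerate. After shrinking $C$, there is an abelian subscheme $B\subset A$, with $A/B$ isotrivial, which lifts to a subgroup scheme $\tilde B\subset G$ that stabilizes $X$.
\end{lemma}
\begin{proof}
Let $B$ be the identity component of the intersection of the subschemes given by Lemma~\ref{lem.deg}, with $B=A$ if there is no pole. Then $A/B$ is isotrivial and the complement $O\subset A_k$ of the poles is stable under $B_k$. On $O\cap U_i$ the coordinates of $z_i|_X$ are integral in codimension one, hence integral by normality. So each component of $X_k\cap\rho^{-1}(O)$ is finite and surjective over $O$.

Let $Y$ be a component of the preimage in $X_k$ of a coset $P+B_k\subset O$. It is complete, and it maps onto $P+B_k$ by the going-down theorem. Thus $Y-Y$ generates an abelian subvariety $\tilde B_k\subset G_k$ with image $B_k$. It meets $V_k$ trivially, so $Y$ is a coset of it. As ${\rm Hom}(B_k,V_k)=0$, the lift $\tilde B_k$ is unique. It is therefore independent of $Y$ and defined over the function field of $C$. The $Y$ cover a dense subset of $X_k$, and the lemma follows.
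\end{proof}

\subsection{Poles and heights}

Fix a number field $K$ of definition. Absolute values $|\cdot|_v$ on $\Qb$ extend the standard ones on $\QQ$, and the absolute value of a vector is the maximum over its coordinates. We denote by $c_v\ge1$ constants that depend only on the place of $\QQ$ below $v$ and equal $1$ at almost all such places. For $P\in U_i$ put $\mu_{i,v}(P)=\max_l|T_l/T_i(P)|_v$.

In a fixed group, torsion points of order $N$ have height $O(\log N)$ (cf.~\cite{Co}, \cite{CL}). Over function fields, the integrality of torsion sections of $A^\natural$ is used in \cite{Hu}. We need a local version in families.

\begin{lemma}\label{lem.local}
There are a non-constant regular function $u$ on $C$ and an integer $M$ such that, for every torsion point $x\in\rho^{-1}(U_i)$ of order $N$ and every $v$,
\[
|z_i(x)|_v\le c_v\,\mu_{i,v}(\rho(x))^M\,\max(1,|u(t(x))|_v)\,\max(1,|N|_v^{-1}).
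\]
\end{lemma}
\begin{proof}
Call $i$ \emph{adapted} to $P$ if $\mu_{i,v}(P)=1$; every point has an adapted index. The function
\[
\varphi_{ijl}(P,Q)=s_i(P)+s_j(Q)-s_l(P+Q)\in\Ga^r
\]
is regular on the graph of addition, which is closed in $U_i\times_CU_j\times_CU_l$. So it is a polynomial in the affine coordinates, with coefficients in $\mathcal O(C)$. Take for $u$ a high power of a finite map $C\to\mathbb A^1$. Then
\[
|\varphi_{ijl}(P,Q)|_v\le c_v\max(1,|u(t)|_v)
\]
whenever $i,j,l$ are adapted to $P,Q,P+Q$.

Let $P=\rho(x)$ and choose $i_n$ adapted to $nP$ for each $n\in\ZZ/N\ZZ$. We have
\[
z_{i_{n+1}}((n+1)x)=z_{i_n}(nx)+z_{i_1}(x)+\varphi_{i_ni_1i_{n+1}}(nP,P).
\]
Summing over $n$ shows that $-Nz_{i_1}(x)$ is a sum of $N$ values of the $\varphi_{ijl}$. This proves the bound for $i=i_1$, at finite and at infinite places. For general $i$, the difference $z_i-z_{i_1}$ is a polynomial over $\mathcal O(C)$ in the $T_l/T_i$ and the $T_l/T_{i_1}$. It is bounded as required once $M$ and the power defining $u$ are large.
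\end{proof}

\begin{lemma}\label{lem.hD}
Let $Z$ be a pole of a multisection $X$. There are a smooth projective variety $\bar X$, birational to $X$ and mapping to $\bar C$, and a prime divisor $D\subset\bar X$ dominating $Z$, such that
\[
h_D(x)\le\log N(x)+O(1)
\]
for all torsion points $x$ in a dense open subset of $X$.
\end{lemma}
\begin{proof}
The valuation in the definition of a pole gives a prime divisor on the normalization of $A$ in the function field of $X$. Compactify this normalization and resolve, obtaining $\bar X$ and the strict transform $D$. We arrange that the maps to $\bar C$ and $\PP^m$ are morphisms. We also arrange that $1/z$ and $u/z$ are morphisms to $\PP^1$ for every non-zero coordinate $z$ of every $z_i|_X$.

Let $y\in D$ and choose $i$ with $T_i(y)\ne0$. Then $Z$ meets $U_i$, so some coordinate $z$ of $z_i$ has a pole along $D$. Put $f=1/z$ if $u(y)\ne\infty$, and $f=u/z$ otherwise. Since $D$ dominates $\bar C$, the morphism $f$ vanishes at the generic point of $D$, hence on all of $D$. Thus $y$ has an affine neighbourhood on which $D$ has an equation $e$, and on which $f/e$, the $T_l/T_i$, and $u$ (respectively $1/u$) are regular.

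Cover $\bar X$ by finitely many such neighbourhoods and by affine open sets disjoint from $D$. By completeness, for each $v$ every point lies in a member of this cover on which its affine coordinates are at most $c_v$ (cf.~\cite{BG}, \S2.6). If this member meets $D$, Lemma~\ref{lem.local} bounds the local height of a torsion point $x$:
\[
\lambda_{D,v}(x)\le-\log|f(x)|_v+\log c_v\le\log\max(1,|N|_v^{-1})+\log c_v ,
\]
where $c_v$ is enlarged at each step. Otherwise $\lambda_{D,v}(x)\le\log c_v$. Summing over $v$ with the usual weights gives the lemma.
\end{proof}

Let $h\ge0$ be a height on $\bar C$ attached to a divisor of degree one. The use of Siu's criterion together with the Betti form in the next proof is taken from \cite{DGH}.

\begin{proposition}\label{pro.height}
If a multisection $X$ has a non-degenerate pole, then
\[
h(t(x))\le c\,(1+\log N(x))
\]
for some constant $c$ and all torsion points $x$ in a dense open subset of $X$.
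\end{proposition}
\begin{proof}
Take $\bar X$ and $D$ as in Lemma~\ref{lem.hD}, and let $F$ be the class of a fibre of $\bar X\to\bar C$. For $n\ge1$ choose a smooth projective modification $\bar X_n\to\bar X$ on which $x\mapsto n\rho(x)\in\PP^m$ is a morphism. Let $L_n$ be the pull-back of $\mathcal O(1)$; it is nef. We keep the same letters for classes on $\bar X$ and their pull-backs. Fix a very ample $\Lambda$ on $\bar X$. We claim that, for constants $d,\kappa>0$,
\begin{equation}\label{eq.int}
L_n^g\cdot F=d\,n^{2g},\qquad L_n^g\cdot D\ge\kappa\,n^{2g},\qquad L_n^i\cdot\Lambda^{g+1-i}=O(n^{2i}).
\end{equation}

The first formula is computed on a general fibre. For the second, choose a closed disc in $C(\CC)$ above which $\omega^g$ has positive integral on $Z$. Above this disc the Fubini--Study form is at least $\kappa_0\omega$ for some $\kappa_0>0$, so its pull-back by $[n]$ is at least $\kappa_0n^2\omega$. This gives the bound on the strict transform of $D$. The other components of the pull-back of $D$ contribute non-negatively.

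For the third, a general curve cut out by $g$ members of $|\Lambda|$ lies in the locus where $\bar X_n\to\bar X$ is an isomorphism. It has degree $d'=\Lambda^g\cdot F$ over $\bar C$ and defines a point $P\in A(k)$. If $h_k$ is the Weil height on $\PP^m(k)$, then
\[
L_n\cdot\Lambda^g=d'h_k(nP)\le d'n^2\bigl(h_k(P)+O(1)\bigr)=n^2\bigl(L_1\cdot\Lambda^g+O(1)\bigr),
\]
by comparison with the N\'eron--Tate height on $A_k$. The case of general $i$ follows from the Khovanskii--Teissier inequalities (\cite{La}, \S1.6).

By the Silverman--Tate theorem \cite{Si}, the Weil and N\'eron--Tate heights on $A_t$ differ by $O(h(t)+1)$. So there is an integer $a\ge0$ such that every torsion point of $A_t$ has Weil height at most $a\,h(t)+O(1)$. Write $D\sim\Lambda_1-\Lambda_2$ with $\Lambda_1,\Lambda_2$ ample, and fix an integer $j$ with $j\kappa>(a+1)d$. For the nef classes $R=L_n+j\Lambda_1$ and $R'=j\Lambda_2+(a+1)F$, the estimates (\ref{eq.int}) give
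\[
R^{g+1}-(g+1)R^g\cdot R'=L_n^{g+1}+(g+1)L_n^g\cdot\bigl(jD-(a+1)F\bigr)+O(n^{2g-2}).
\]
Fix $n$ so large that this is positive. By Siu's criterion (\cite{La}, 2.2.15), the class $R-R'=L_n+jD-(a+1)F$ is then big. Its height is therefore bounded below on a dense open set. At a torsion point $x$ of this set we get
\[
(a+1)\,h(t(x))\le a\,h(t(x))+j\,h_D(x)+O(1),
\]
and Lemma~\ref{lem.hD} concludes the proof.
\end{proof}

\section{The dimension inequality}

We now carry out the strategy of \cite{PZ} in $A^\natural$. The theorem of Pila and Wilkie \cite{PW} says the following. For a definable $R\subset\RR^n$ and $\delta>0$, all but $O(T^\delta)$ of the rational points of $R$ of height at most $T$ lie on connected semi-algebraic subsets of $R$ of positive dimension.

We say that $X\subset G$ has \emph{large orbits} if there are a dense open $U\subset X$ and constants $c,\kappa>0$ such that
$N(x)\le c\,[K(x):K]^\kappa$ for all torsion points $x\in U$.

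\begin{proposition}\label{pro.count}
Let $X\subset A^\natural$ be generating, with dense torsion and large orbits. Then $\beta$ is submersive on $X$. In particular $\dim X\ge2g$.
\end{proposition}
\begin{proof}
We use induction on $g$, the case $g=0$ being trivial. By Lemma~\ref{lem.hor} we may assume that $\beta$ is an immersion on a smooth dense open set $S\subset U$, defined over $K$. Then $S$ contains finitely many torsion points of each order.

Take the sets $\Omega$ of Lemma~\ref{lem.def}. Split each $\Omega_\RR$ into finitely many definable pieces that $\beta$ maps homeomorphically onto their images. A torsion point of $S$ of order $N$ has $\gg N^{1/\kappa}$ conjugates. At each of them $\beta$ is rational of height $O(N)$. So for large $N$ some conjugate $x$ has $\beta(x)$ on a connected semi-algebraic set of positive dimension inside the image of its piece. Nash curve selection gives a real-analytic algebraic arc in that set starting at $\beta(x)$. Its complexification lifts to a germ $\alpha$ as in Proposition~\ref{pro.arc}. Let $\Sigma$ be the set of torsion points of $S$ that admit such a germ. It meets all but finitely many Galois orbits of torsion points of $S$, so it is dense.

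Call a subspace $W\subset\RR^{2g}$ \emph{flat} at $x\in\Omega_\RR$ if the germ of $\beta(x)+W$ lies in the image of $(S,x)$. Let $W\ne0$ be maximal among the subspaces flat at $x$, with basis $(w_l)$. Apply Proposition~\ref{pro.arc} to the lift of $u\mapsto\beta(x)+\sum_lu^lw_l$. It gives a rational Hodge substructure whose real span contains $W$ and is flat at $x$. So $W$ is itself rational and a Hodge substructure of $H_1(A_{t(x)},\RR)$. As $x$ varies, these maximal subspaces form a set that is definable and countable, hence finite; this device is used in \cite{HP}.

Therefore we can choose $\Omega$ and $W\ne0$ such that $W$ is maximal flat at a dense set of points of $\Sigma\cap\Omega$. Consider all $x\in\Omega_\RR$ at which $W$ is maximal flat. Their images $t(x)$ form an infinite definable set, which must contain a transcendental point. Hence $W=H_1(B_t,\RR)$ for an abelian subscheme $B\ne0$. The image of $d\beta$ contains $\Lie B^\natural$ at a dense set of points. This condition is closed on $S$, so it holds everywhere.

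Let $q\colon A^\natural\to(A/B)^\natural$ be the quotient map and $X'$ the closure of $q(X)$. Then $X'$ is generating and has dense torsion. It remains to show that the Betti map $\beta'$ of $(A/B)^\natural$ is submersive on $X'$. By Lemma~\ref{lem.hor} we may assume that it is immersive. At a general point of $X$ the maps $dq$ and $d(\beta'\circ q)$ then have the same kernel, of dimension $\dim W$. So $X=q^{-1}(X')$. By induction it suffices to prove that $X'$ has large orbits.

The closed sets $F_n=\{x\in X: x+B^\natural_{t(x)}[n!]\subset X\setminus U\}$ decrease, so they stabilize at some $F_{n_0}$. This set is stable under the torsion of $B^\natural$, hence under $B^\natural$. It is thus the preimage of a proper closed subset $F'\subset X'$. Choose an abelian subscheme $B_1$ complementary to $B$; then $q$ is finite and surjective on $B_1^\natural$. A torsion point $x'\in X'\setminus F'$ lifts to $B_1^\natural$. Adding a suitable point of $B^\natural[n_0!]$, we obtain a torsion point $x\in U$ above $x'$. Since $N(x')\le N(x)$ and $[K(x):K]\ll[K(x'):K]$, the variety $X'$ has large orbits.
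\end{proof}

Denote by $h_F$ the stable Faltings height.

\begin{corollary}\label{cor.crit}
Let $X\subset G$ be generating, with dense torsion. Suppose that $h_F(A_{t(x)})\le c\,(1+\log N(x))$ for the torsion points of a dense open subset of $X$. Then $\dim X\ge g+r$.
\end{corollary}
\begin{proof}
An abelian variety of dimension $g$ over a number field of degree $d$ has at most $c'(d\max(1,h_F))^{\kappa}$ rational torsion points, where $c'$ and $\kappa$ depend only on $g$ (\cite{Re}, Proposition~2.9; see also \cite{Da}). So the variety $X^\natural$ of Lemma~\ref{lem.lift} has large orbits, and Proposition~\ref{pro.count} gives $2g\le\dim X+g-r$.
\end{proof}

\begin{theorem}\label{thm.main}
Let $G$ be a vector extension of rank $r$ of an abelian scheme $A$ of relative dimension $g$ over a smooth curve over $\Qb$. Let $X\subset G$ be generating, with dense torsion. Then $\dim X\ge g+r$ in each of the following cases:
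\begin{itemize}
\item[\rm i)] $A$ is isotrivial;
\item[\rm ii)] $\rho(X)$ is not dense in $A$;
\item[\rm iii)] $X$ is a multisection and $A_k$ has no non-isotrivial elliptic factor.
\end{itemize}
Consequently, if $A_k$ has no non-isotrivial elliptic factor, then
\[
\dim X\ge g+\min(r,2).
\]
\end{theorem}
\begin{proof}
In case i) the Faltings height is constant and Corollary~\ref{cor.crit} applies. In the other cases we may assume $g\ge1$. We have $h_F(A_t)\ll1+h(t)$ (cf.~\cite{Pa}), so it is enough to bound $h(t)$.

In case ii), let $Z$ be the closure of $\rho(X)$. It is generating, so the union of its multiples is dense in $A$. For such a subvariety, density of torsion implies $\dim Z\ge g$ (\cite{GH}, Theorem~1.1). Thus $Z$ is a divisor, and it is non-degenerate by Lemma~\ref{lem.deg}. On a dense open subset of a non-degenerate subvariety one has $h(t)\ll1+\hat h$, where $\hat h$ is the N\'eron--Tate height (\cite{DGH}, Theorems~1.6 and~B.1). So $h(t(x))$ is bounded on the torsion points of a dense open subset of $X$, and Corollary~\ref{cor.crit} applies.

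In case iii), if $X$ has a non-degenerate pole we combine Proposition~\ref{pro.height} with Corollary~\ref{cor.crit}. Otherwise $X$ is stable under the subgroup $\tilde B$ of Lemma~\ref{lem.nopole}. The quotient $G/\tilde B$ is a vector extension of rank $r$ of the isotrivial scheme $A/B$. Case i) for $X/\tilde B$ then gives the inequality.

For the last assertion, either $\dim X\ge g+2$, or we are in case ii) or iii).
\end{proof}

\begin{example}\label{ex.sharp}
The bound (\ref{eq.rmm}) is sharp. Let $G$ be a quotient of $A^\natural$. Take a hypersurface $X\subset G$ that is smooth at a torsion point $x$ and transversal there to the torsion curve. On the preimage of $X$ in $A^\natural$, the map $\beta$ is a local isomorphism at the torsion lift of $x$. The rational points near a rational point of $\CC^{2g}$ lie in no proper analytic subset. So torsion is dense in $X$, and $\dim X=g+r$.
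\end{example}

\begin{remark}\label{rem.limits}
Two cases of (\ref{eq.rmm}) escape the argument. The first is that of multisections all of whose poles are degenerate, when $A$ has a non-isotrivial elliptic factor. The second occurs only for $r\ge3$: a subvariety of codimension two can then dominate $A$ with fibres of positive dimension. By Proposition~\ref{pro.count}, what is missing in both cases is the lower bound for Galois orbits.
\end{remark}

\section{Finiteness results}

In this section $A_k$ is simple of dimension $g\ge2$. We say that a set of torsion points is \emph{of bounded order} if the orders are bounded after finitely many fibres are discarded.

\begin{corollary}\label{cor.fin}
Let $G$ be a quotient of $A^\natural$ by a vector subgroup, with $r\ge2$. The torsion points of any closed subset of $G$ of dimension at most $g+1$ are of bounded order.
\end{corollary}
\begin{proof}
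Let $Y$ be a component of the closure of these points that dominates $C$. By Theorem~\ref{thm.main} it is not generating. A proper subgroup of $G_k$ has proper, hence finite, image in $A_k$. So $\rho(Y)\subset A[n]$ for some $n$. The other components lie in finitely many fibres.
\end{proof}

For instance, take a one-parameter family of curves of genus two whose generic Jacobian is geometrically simple. The rank one connections on its fibres form a variety of dimension five. In any closed subset of codimension at least two, the connections with finite monodromy are of bounded order. By Example~\ref{ex.sharp} this fails in codimension one.

A non-torsion section of an elliptic scheme has finitely many tangencies with torsion curves, apart from constant cases (cf.~\cite{CDMZ}, \cite{UU}). In higher dimension one can consider a whole foliation.

\begin{corollary}
Suppose that the Kodaira--Spencer map of $A$ has generic rank at least two. Let $\mathcal F$ be an algebraic foliation by curves on $A$. The torsion points at which $\mathcal F$ is regular and tangent to the torsion curve are of bounded order.
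\end{corollary}
\begin{proof}
Shrink $C$ and fix a nowhere vanishing vector field $\partial$ on it. The tangent vectors of $A$ that project to $\partial$ form an extension $J$ of $A$ by $\Lie A$, whose class is the Kodaira--Spencer class. So the image $G$ of $A^\natural$ in $J$ has $r\ge2$. The torsion points of $J$ lie in $G$, and they are the vectors tangent to the torsion curves. We may assume that $\mathcal F$ is not vertical; it is then a rational section of $J\to A$. Apply Corollary~\ref{cor.fin} to the intersection of $G$ with the closure of this section.
\end{proof}

Finally, let $A$ be principally polarized by a symmetric relative divisor $\Theta$ that does not contain the zero section. On $A_t(\CC)$ let $\|\theta\|$ be the norm of the canonical section of $\mathcal O(\Theta_t)$, for a metric with invariant curvature.

\begin{corollary}
The torsion points outside $\Theta$ that are critical points of $\|\theta\|$ on their fibre are of bounded order.
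\end{corollary}
\begin{proof}
Discard the fibres with $0\in\Theta_t$ and identify $A$ with $A'$. For $P\in A_t\setminus\Theta_t$, the line bundle of degree zero attached to $P$ has the rational section $s_P(y)=\theta(y+P)/\theta(y)$, which is regular and non-zero at the origin. Exactly one connection on this bundle satisfies $\nabla s_P=0$ at the origin. This defines an algebraic section of $A^\natural\to A$ over $A\setminus\Theta$.

The unitary connection is given by $\nabla s_P=(\partial\log\|s_P\|^2)\,s_P$. Since $\|\theta\|$ is even, it coincides with the connection just defined exactly when $P$ is critical. If $P$ is torsion, the unitary connection is its torsion lift. Now apply Corollary~\ref{cor.fin} to the closure of the section.
\end{proof}

The hypothesis $g\ge2$ is needed here. For elliptic curves the critical torsion points correspond to zeros of Eisenstein series of weight one, and their orders are unbounded (cf.~\cite{CKLW}).

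\end{document}
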